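# The exact lifespan of KdV solutions with non-decaying data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the maximal existence time of the Korteweg–de Vries equation for every bounded initial datum, and for a much larger class of rough and step-like data. The lifespan is given by an explicit phase-space integral. It is infinite for bounded Hölder data, for almost every sample of a stationary process of finite variance, and for semibounded data that are square integrable at $+\infty$. It can be finite, and it is zero for some smooth data that tend to zero. We also prove uniqueness with no condition on the solution at spatial infinity, by recovering the solution from the Weyl functions of the datum through a linear problem.

## 1. Introduction

We consider real solutions of
$$q_t+q'''=6qq',\qquad q(0)=q_0,\qquad x\in\mathbb R, \tag{KdV}$$
and write $L_q=-\partial_x^2+q$.

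Grudsky and Rybkin [GR1] solved (KdV) by inverse scattering when $L_{q_0}$ is bounded below and $q_0$ decays rapidly at $+\infty$. Their main open problem is how far this decay can be relaxed. They conjectured that a suitable transform exists for data that are square integrable at $+\infty$, and asked for one that unifies the decaying and periodic cases. Behind these problems lies Zakharov's question of what happens to a general bounded datum (see [R1]).

### Previous results

- **Rough data.** KdV is well posed in $H^{-1}$ on the circle [KT] and on the line [KV]. It is also solvable for white noise [KMV], and for $H^{-1}$ perturbations of certain regular backgrounds [La].
- **Step-like data.** The decay condition was relaxed to $\int^\infty x^{5/2}|q_0|<\infty$ in [GR2]. Data in $L^1\cap L^2$ supported on $(0,\infty)$ are treated in [R2].
- **Non-decaying data.** Kotani [Ko] constructed global solutions for sufficiently smooth bounded ergodic data. Zhang [Z] removed ergodicity and requires five bounded derivatives. Kong, Kotani and Zhang [KKZ] treat certain smooth unbounded data.
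- **Uniqueness.** Chapouto, Killip and Vişan [CKV] proved uniqueness of bounded solutions; see also [O] for "green solutions" at low regularity. Cohen and Kappeler [CK] found nonzero smooth solutions with zero data, on a region that is not a full strip.

### New results

A **solution** on $[0,T]$ is a real distributional solution
$$q\in C([0,T];H^{-1}_{\rm loc})\cap L^2([0,T];L^2_{\rm loc})$$
whose Lax pair is compatible. This means that for every $z\in\mathbb C$, every solution of $L_{q(0)}\psi=z\psi$ extends to some $\psi\in C([0,T];H^1_{\rm loc})$ with
$$\psi''=(q-z)\psi,\qquad \psi_t+\psi'''=3(q+z)\psi'. \tag{1.1}$$
We call such a $\psi$ a *Lax solution*. Compatibility is automatic for distributional solutions in $L^\infty_tL^2_{\rm loc}$ (Lemma 2.1). In particular, all classical and all locally bounded solutions are included. Nothing is assumed as $|x|\to\infty$.

Let $m_\pm(z)$ be the Weyl functions of $q_0$, normalized in Section 2. Write $z=k^2$ with $\operatorname{Im}k>0$.

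**Theorem 1 (uniqueness and inverse transform).** *Let $q_0\in H^{-1}_{\rm loc}$ be in the limit point case at $+\infty$. Then (KdV) has at most one solution on $[0,T]$. If it has one, then for each $(t,x)$ there is exactly one pair $A,B$ of entire functions of $z$, of finite order, such that*
$$\big(A(z)+m_\pm(z)B(z)\big)\,e^{\mp i(kx+4k^3t)}\longrightarrow1\quad\text{as }z\to\infty\text{ along every non-real ray.} \tag{1.2}$$
*The solution is $q=z+\psi''/\psi$, where $\psi=A+m_+B$ and $z\notin\mathbb R$.*

For example, a classical solution on a strip with zero datum vanishes, whatever its growth. This is false for the Airy equation.

Fix a real even $\varphi\in C_c^\infty(-1,1)$ with $\int\varphi^2=1$, and put $\varphi_y=\varphi(\cdot-y)$. Using the unitary Fourier transform, define
$$S_f(y,\xi)=|\widehat{\varphi_yf}(\xi)|^2,\qquad X_R^\pm(f)=\int_{0<\pm y<R}\int\frac{S_f(y,\xi)}{R+\xi^2}\,d\xi\,dy .$$
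Call $f$ **tame at $\pm\infty$** if $\sup_{R\ge1}X_R^\pm(f)<\infty$. Elements of $H^{-1}(\mathbb R)$ are tame at both ends. So are functions with $\sup_{R\ge1}R^{-1}\int_{-R}^Rf^2<\infty$, and hence all bounded functions. Finally, put
$$\mathcal N_T(f)=\iint_{1<y<3T\xi^2}\frac{S_f(y,\xi)}{\xi^2}\,d\xi\,dy,\qquad T^*(f)=\sup\{T\ge0:\mathcal N_T(f)<\infty\}.$$
Waves of frequency $\xi$ move left with speed $3\xi^2$. So $\mathcal N_T$ measures the $H^{-1}$ mass that reaches the origin by time $T$.

**Theorem 2 (exact lifespan).** *Let $q_0\in H^{-1}_{\rm loc}$ be real and tame at $+\infty$. Suppose that either*

(a) *$q_0$ is tame at $-\infty$, or*

(b) *$L_{q_0}$ is bounded below.*

*Then (KdV) has exactly one solution on $[0,T]$ if $0<T<T^*(q_0)$, and no solution on $[0,T]$ if $T>T^*(q_0)$.*

**Corollary 3.**

1. *Assume (a) or (b). Suppose that near $+\infty$ we have $q_0=f_1+f_2+f_3$, where*
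$$f_1\in H^{-1}(\mathbb R),\qquad \sup_y\|\varphi_yf_2\|_{H^s}<\infty\ \text{ for some }s>0,\qquad \int^\infty f_3^2\,\frac{dx}x<\infty .$$
*Then there is a unique solution for all $t\ge0$.*
2. *If $q_0$ is a measurable stationary process with $\mathbb E\,q_0(0)^2<\infty$, then almost surely there is a unique solution for all $t\in\mathbb R$.*
3. *Let $q_0$ be bounded. If $q_0=\cos(x^{3/2})$ for large $x$, the lifespan is exactly $4/27$. If $q_0=(\log x)^{-1/4}\cos\big(x^{3/2}(\log x)^{1/4}\big)$ for large $x$, there is no solution on any strip.*

Part 1 covers $L^p$ behavior at $+\infty$ for every $1\le p<\infty$. Together with Theorem 1, it gives global existence and an inverse transform in the class conjectured in [GR1]. The transform is the same for decaying and periodic data.

Part 1 also replaces the five derivatives of [Z] by any Hölder exponent, and part 3 shows that boundedness and continuity do not suffice. It further covers $\operatorname{sgn}\sin x+\operatorname{sgn}\sin\alpha x$, for which global existence was left open in [CKV].

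These results have limits. The transform is the linear problem (1.2), not a Fredholm determinant. The solutions we construct need not be bounded or smooth. Non-existence refers to solutions as defined above, not to renormalized objects for which $q^2$ is not locally integrable. We make no claim at $T=T^*$.

### Method

The main new tools are a monotonicity formula for the Lax pair that does not involve $q$ (Lemma 2.2), a transport law for $S_q$ with summable errors (Proposition 5.1), and a space-time sum rule (Section 7).

We also use Kato's local smoothing argument, the Miura–Gardner transformation, microscopic conservation laws in the spirit of [KV], and the almost analytic extensions of Dyn'kin and Helffer–Sjöstrand. Problem (1.2) is of Baker–Akhiezer type, as in [Ko]. Its uniqueness proof is modelled on Bennewitz's proof of the Borg–Marchenko theorem [B]. Section 7 is inspired by the step-by-step sum rules of Killip and Simon.

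**Notation.** Throughout,
$$z=E+i\eta=k^2,\qquad \kappa=|k|,\qquad \beta=\operatorname{Im}k,\qquad \delta=|\eta|/|z|,$$
so that $\beta\ge\delta\kappa/2$. We write $a\preceq b$ for $a\le C\delta^{-C}b$. We set
$$\|f\|_y=\|f\|_{L^2(y-1,y+1)},\qquad \|f\|_{-1,\kappa}^2=\int\frac{|\hat f(\xi)|^2}{\kappa^2+\xi^2}\,d\xi .$$

## 2. The Lax pair

### Weyl solutions

Write $q=U'$ with $U\in L^2_{\rm loc}$ and $\int_0^1U=0$. The equation $L_q\psi=z\psi$ is the system
$$\psi'=U\psi+\psi^{[1]},\qquad (\psi^{[1]})'=-U\psi^{[1]}-(U^2+z)\psi, \tag{2.1}$$
whose coefficients are locally integrable. For $\eta\ne0$ put
$$I=\eta^{-1}\operatorname{Im}(\bar\psi\psi'),\qquad\text{so that}\qquad I'=-|\psi|^2 .$$

Call $\psi$ a *right Weyl solution* if $I>0$ on $\mathbb R$, and a *left Weyl solution* if $I<0$ on $\mathbb R$. Both exist, as limits of normalized solutions vanishing at $x=\pm n$. They have no zeros, and they are square integrable at the corresponding end.

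In the limit point case at $+\infty$, the right Weyl solution $\psi_+$ is unique up to a factor, and $m_+=\psi_+^{[1]}(0)/\psi_+(0)$ is analytic off $\mathbb R$ (see [EGNT]). We define $m_-$ by the same formula from any left Weyl solution.

*Tameness at $+\infty$ implies the limit point case.* Let $f$ be supported in $(R,4R)$. The identity $q=\int\varphi_y^2q\,dy$ and Cauchy–Schwarz give
$$\Big|\int q|f|^2\Big|\lesssim X^+_{5R}(q)^{1/2}\,R^{-1/4}\big(\|f'\|_2^2+R\|f\|_2^2\big).$$
Let $u$ solve $L_qu=zu$ and be square integrable at $+\infty$. Testing the equation with a cutoff of $u$ gives $\|u'\|_{L^2(2R,3R)}\lesssim R^{1/2}$ for large $R$. The Wronskian of two such solutions is constant, and its integral over $(2R,3R)$ is $O(R^{1/2})$. So it is zero.

### The time evolution as an ODE

Let $q\in C_tH^{-1}_{\rm loc}\cap L^2_tL^2_{\rm loc}$, and let $|z|\le\varrho$ with $\varrho\ge1$. Put $\ell=c\varrho^{-1/2}$ and
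$$\phi_j(x)=\ell^{-1}\varphi(x/\ell-j)^2,\qquad \gamma_j=\int\phi_j\psi\qquad(j=1,2).$$
Rescaling $(0,3\ell)$ to $(0,3)$ multiplies $\|U\|_2$ by $\ell^{1/2}$ and $z$ by $\ell^2$. Choose $c$ small in terms of $\sup_t\|U(t)\|_{L^2(0,1)}$. Then the rescaled solutions of (2.1) are $H^1$-close to affine functions.

Hence $\gamma=(\gamma_1,\gamma_2)$ are coordinates on the solution space, and
$$\|\psi\|_{H^1(0,3\ell)}\le C\varrho^C|\gamma|,\qquad \|\psi\|_{H^1(J)}\le e^{C_J\varrho}|\gamma|$$
for every bounded interval $J$. The solution with given coordinates is analytic in $z$. It depends continuously, in $H^1_{\rm loc}$, on $q(t)\in H^{-1}_{\rm loc}$.

Testing (1.1) against $\phi_j$ gives
$$\dot\gamma_j=\int\phi_j'''\psi+3\int\phi_j(q+z)\psi'. \tag{2.2}$$
This is a linear ODE for $\gamma$. Its coefficients are analytic in $z$ and bounded by $C\varrho^C(1+\|q(t)\|_{L^2(0,1)})$.

Thus, for a solution $q$, the maps $\psi(s)\mapsto\psi(t)$ are linear bijections between solution spaces. Let $A$ and $B$ be the Lax solutions with $(\psi,\psi^{[1]})(0,0)=(1,0)$ and $(0,1)$. For each $(t,x)$ they are entire in $z$ and of finite order, and they have no common zero.

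**Lemma 2.1.** *Every real distributional solution $q\in L^\infty([0,T];L^2_{\rm loc})$ is a solution.*

*Proof.* After modification on a null set, $q$ is weakly continuous in $L^2_{\rm loc}$, hence continuous in $H^{-1}_{\rm loc}$. Its spatial mollification satisfies
$$\partial_tq_\epsilon+q_\epsilon'''-6q_\epsilon q_\epsilon'=F_\epsilon',\qquad F_\epsilon=3(q^2)_\epsilon-3q_\epsilon^2\to0\ \text{ in }L^1_tL^1_{\rm loc}.$$
Solve (2.2) for $q_\epsilon$ with prescribed initial coordinates. Let $\psi_\epsilon(t)$ be the solution of $L_{q_\epsilon(t)}\psi=z\psi$ with the resulting coordinates. Then $\psi_\epsilon$ converges in $C_tH^1_{\rm loc}$.

The residual $\mathcal R=\partial_t\psi_\epsilon+\psi_\epsilon'''-3(q_\epsilon+z)\psi_\epsilon'$ satisfies $\int\phi_j\mathcal R=0$. The usual Lax computation gives
$$\mathcal R''-(q_\epsilon-z)\mathcal R=F_\epsilon'\psi_\epsilon .$$
Let $\chi$ be a cutoff equal to $1$ on $J\supset[0,1]$, and let $G$ be the Cauchy kernel of this equation. A particular solution on $J$ is
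$$-\int_{-\infty}^x\partial_s\big[G(x,s)\psi_\epsilon(s)\big]\,\chi(s)F_\epsilon(s)\,ds .$$
It is $O(\|\chi F_\epsilon\|_1)$, because $G$ and $\psi_\epsilon$ are locally bounded in $C^1$, uniformly in $\epsilon$ and $t$. The homogeneous part of $\mathcal R$ has coordinates of the same size. So $\mathcal R\to0$ in $L^1_tL^\infty(J)$, and the limit of $\psi_\epsilon$ satisfies (1.1). ∎

**Lemma 2.2 (monotonicity).** *Let $\psi$ be a Lax solution. If $z$ is real, then $\operatorname{Im}(\bar\psi\psi')$ is constant in $(t,x)$. If $z$ is not real, then*
$$I(t,x)\le I\big(s,\;x-\pi+(6E-2)(t-s)\big)\qquad\text{for }s\le t. \tag{2.3}$$

*Proof.* Locally $\psi\in C_tH^1\cap L^2_tH^2$, and $F=3(q+z)\psi'\in L^1_tL^2_x$. Mollification in $x$ therefore justifies
$$(\partial_t+\partial_x^3)(\bar\psi\psi')=\bar F\psi'-\bar\psi'F+(\bar\psi F+3\bar\psi'\psi'')'.$$
Take imaginary parts. All terms containing $q$ cancel, and $V=\operatorname{Im}(\bar\psi\psi')$ satisfies
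$$V_t+V'''-6EV'=-6\eta|\psi'|^2,\qquad V'=-\eta|\psi|^2 .$$
This proves the first claim.

For the second, let $\phi(u)=\cos^4u$ for $|u|\le\pi/2$, and $\phi=0$ elsewhere. Put $u=x-y+(6E-2)t$. Integration by parts gives
$$\frac d{dt}\int\phi(u)I\,dx=\int(\phi''-2\phi)|\psi|^2-6\int\phi|\psi'|^2=-6\int\phi\,|\psi'-\psi\tan u|^2\le0 .$$
Since $I$ is nonincreasing in $x$, its $\phi$-average lies between its values at the two ends of the support. This gives (2.3). ∎

By (2.3), left Weyl solutions remain left Weyl solutions forward in time. Right Weyl solutions remain right Weyl solutions backward in time. Start from a right Weyl solution at time $T$. If $q_0$ is limit point at $+\infty$, it must arrive at a multiple of $\psi_+$. Therefore
$$\psi_\pm=A+m_\pm B\ \text{ are right and left Weyl solutions for every }t\in[0,T]. \tag{2.4}$$

## 3. The Riccati variable

Where $\psi\neq0$, put $w=\psi'/\psi-ik$. Then
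$$q=w'+2ikw+w^2. \tag{3.1}$$

**Lemma 3.1.** *Let $q\in H^{-1}_{\rm loc}$ be real and $z\notin\mathbb R$. Suppose that*
$$a:=\Big(\int_{y-20}^{y+20}\|\varphi_sq\|_{-1,\kappa}^2\,ds\Big)^{1/2}\le K,\qquad \kappa\ge\kappa_0(K).$$
*Let $L_q\psi=z\psi$ and $I(y+20)>0$. If $\delta<\kappa^{-1/4}$, assume also that $\psi$ belongs to an analytic family of such solutions, parametrized by $\{z':|z'-z|<|z|/2,\ \eta\operatorname{Im}z'>0\}$. Then*
$$\|w\|_y\le C\delta^{-9}(a+\kappa^{-1}),$$
*where $C$ depends only on $\varphi$.*

*Proof.* First let $\delta\ge\kappa^{-1/4}$. The distribution $p=\int_{y-20}^{y+20}\varphi_s^2q\,ds$ equals $q$ on $|x-y|<19$, and $\|p\|_{-1,\kappa}\lesssim a$.

The operators $(\partial\pm2ik)^{-1}$ have norm $O(\delta^{-1})$ from $\|\cdot\|_{-1,\kappa}$ to $L^2$, and norm $O(\beta^{-1/2})$ from $L^1$ to $L^2$. Since $\delta^{-1}\beta^{-1/2}\lesssim\kappa^{-1/8}$, the contraction principle gives $w_\pm$ with
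$$w_\pm'\pm2ikw_\pm+w_\pm^2=p,\qquad \|w_\pm\|_2\lesssim\delta^{-1}a\ll\beta .$$

Choose a generic point $x_0\in(y-1,y+1)$ with $|w_\pm(x_0)|\le\kappa/2$. The functions $u_\pm=\exp\int_{x_0}^x(\pm ik+w_\pm)$ are independent solutions on $|x-y|<19$. Normalize $\psi=c_+u_++c_-u_-$ by $|c_+|+|c_-|=1$. Then
$$\int_{x_0}^{y+19}|\psi|^2\le I(x_0)\le2\kappa/|\eta|\le1 .$$
On $[y+17,y+18]$ we have $|u_+|\le1$ and $|u_-|\ge e^{15\beta}$. Hence $|c_-|\le2e^{-15\beta}$. On $(y-1,y+1)$ we have $|u_-/u_+|\le e^{5\beta}$, and so
$$|w-w_+|\lesssim e^{-10\beta}(\kappa+|w_+|+|w_-|).$$
Thus $\|w\|_y\lesssim\delta^{-1}a+\kappa^{-1}$.

Now let $\delta<\kappa^{-1/4}$, say with $\eta>0$. For almost every $x\in(y-1,y+1)$, the function $m=\psi'/\psi$ is analytic with positive imaginary part in the disc of radius $|z|/8$ about $z_0=E+i|z|/8$. Carathéodory's inequality gives $|m(z)|\lesssim\delta^{-1}|m(z_0)|$. The first case applies at $z_0$. Hence
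$$\|w\|_y\lesssim\delta^{-1}\kappa\le\delta^{-9}\kappa^{-1}. \qquad∎$$

### Conservation laws

Let $\psi$ be a Lax solution, in a region where it does not vanish. Put $\Lambda=\log\psi-ikx-4ik^3t$. Since $\psi\in C_tH^1$ and $\psi_t\in L^2_tH^{-1}$ locally, the chain rule applies, and (1.1) gives
$$\Lambda'=w,\qquad \Lambda_t=-w''+\Gamma,\qquad \Gamma:=6ikw^2+2w^3. \tag{3.2}$$
This holds for either square root $k$ of $z$.

Write $\langle f\rangle=\int\varphi_y^2f\,dx$, and define the following functions of $(t,y,z)$:
$$W=\langle w^2\rangle,\quad Q=\langle q^2\rangle,\quad P=-\langle4ikw^3+\Gamma'+(w^2)''\rangle,\quad H=-2ik\langle\Lambda\rangle-\langle w\rangle .$$
Equations (3.1) and (3.2) give
$$H_y=W-\langle q\rangle,\qquad H_t=12zW+P+\langle q''\rangle . \tag{3.3}$$
Equating mixed derivatives and using (KdV), we obtain
$$W_t=\partial_y(3Q+12zW+P). \tag{3.4}$$

With $S=S_{q(t)}$, the quadratic part of $W$ is
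$$W_0=\int\frac{S\,d\xi}{\xi^2-4z},\qquad\text{and}\qquad 3Q+12zW_0=\int\frac{3\xi^2S\,d\xi}{\xi^2-4z}. \tag{3.5}$$

**Lemma 3.2.** *If $\kappa\ge1$ and $\|w\|_y\preceq1$, then*
$$|W-W_0|\preceq\kappa^{-1/2}\|w\|_y^2,\qquad |P|+\kappa\int_{y-1}^{y+1}|w|^3\preceq\kappa^{3/2}\|w\|_y^2+\kappa^{-1/2}\|q\|_y^2 .$$

*Proof.* Let $v=(\partial+2ik)^{-1}(\varphi_yq)$. By Plancherel, $\int v^2=W_0$. By (3.1),
$$\varphi_yw-v=(\partial+2ik)^{-1}(\varphi_y'w-\varphi_yw^2).$$
The $L^2$ norm of this is $\lesssim\beta^{-1}\|w\|_y+\beta^{-1/2}\|w\|_y^2$. This gives the first bound.

On $(y-1,y+1)$, equation (3.1) also gives
$$\|w\|_\infty^2\lesssim\|w\|_y^2+\int|ww'|\lesssim\kappa\|w\|_y^2+\|w\|_y\|q\|_y+\|w\|_\infty\|w\|_y^2 .$$
Therefore
$$\|w\|_\infty\preceq\kappa^{1/2}+\|q\|_y^{1/2}. \tag{3.6}$$
By Young's inequality,
$$\int|w|^3\preceq\kappa^{1/2}\|w\|_y^2+\|w\|_y^{3/2}\|q\|_y^{1/2}\lesssim\kappa^{1/2}\|w\|_y^2+\kappa^{-3/2}\|q\|_y^2 .$$
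Finally, $|P|\lesssim\kappa\int(|w|^2+|w|^3)$. ∎

## 4. Proof of Theorem 1

Let $q$ be a solution, and let $z\to\infty$ along a non-real ray. By (2.4), Lemma 3.1 applies to $\psi_+$ at every time.

By Dini's theorem, $a\to0$ uniformly in $t$ and locally uniformly in $y$. Hence $\Lambda'=w\to0$ in $C_tL^2_{\rm loc}$. Also
$$\|w(t)\|_0\lesssim\kappa^{-1}\big(1+\|q(t)\|_{L^2(-21,21)}\big).$$
By (3.2) and Lemma 3.2, $\int_0^T|\partial_t\langle\Lambda\rangle|\,dt=O(\kappa^{-1})$ at $y=0$. Since $\Lambda(0,0)=0$, we conclude that $\Lambda(t,x)\to0$.

The same argument applies to $\psi_-$, with $-k$ in place of $k$ and Lemma 3.1 reflected in $x$. So the pair $A,B$ of Section 2 satisfies (1.2).

Evaluate the Wronskian of $\psi_\pm(0)$ at a point of $(0,1)$ where both Riccati variables are bounded. This gives $m_+-m_-=2ik(1+o(1))$.

Now let $\tilde A,\tilde B$ be any entire pair of finite order satisfying (1.2), and put $\tilde\psi_\pm=\tilde A+m_\pm\tilde B$. Then
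$$(m_+-m_-)(A\tilde B-B\tilde A)=\psi_-\tilde\psi_+-\psi_+\tilde\psi_-\longrightarrow0$$
along non-real rays.

An entire function of finite order that is bounded on every non-real ray is constant. Indeed, finitely many such rays cut the plane into sectors narrow enough for the Phragmén–Lindelöf principle. Hence $A\tilde B=B\tilde A$.

Since $A$ and $B$ have no common zero, $(\tilde A,\tilde B)=h\,(A,B)$ with $h$ entire. As a quotient of functions of finite order, $h$ has finite order. It tends to $1$ on non-real rays, so $h=1$.

Thus $m_\pm$ determine $\psi_+$, and $\psi_+$ determines $q=z+\psi_+''/\psi_+$. ∎

## 5. Transport in phase space

For a solution on $[0,\tau]$ put
$$Y_R^\pm(\tau)=\sup_{t\le\tau}X_R^\pm(q(t))+\frac1R\int_0^\tau\!\!\int_{0<\pm x<R}q^2\,dx\,dt .$$
For $\Theta\in C_c^\infty(\mathbb R)$ put
$$\rho(t,y)=\int\Theta\Big(t+\frac y{3\xi^2}\Big)\frac{S}{\xi^2}\,d\xi,\qquad j(t,y)=3\int\Theta\Big(t+\frac y{3\xi^2}\Big)S\,d\xi .$$

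**Proposition 5.1.** *Let $q$ be a solution on $[0,\tau]$, where $\tau\le T$. Suppose that $Y^+_{R'}(\tau)\le K$ for all $R'\ge R$, and that $R\ge R_0(K,\Theta,T)$. Let $\chi\in C_c^\infty(R,\infty)$ satisfy $|\chi|+y|\chi'|\le1$. Then*
$$\Big|\int\chi\rho(\tau)\,dy-\int\chi\rho(0)\,dy+\int_0^\tau\!\!\int\chi'j\,dy\,dt\Big|\le C(K,\Theta,T)\,R^{-1/4}.$$

*Proof.* The error is summable over dyadic scales. By a partition of unity, we may therefore assume that $\operatorname{supp}\chi\subset(R,4R)$ and $Y^+_{5R}\le K$. Use the solution $\psi_+$ of (2.4), so that $W$ is analytic off $\mathbb R$.

Let $\tilde\Theta\in C_c^\infty(\mathbb C)$ extend $\Theta$, with $\bar\partial\tilde\Theta$ vanishing to infinite order on $\mathbb R$. Put
$$b=\frac1z\,\tilde\Theta\Big(t+\frac y{12z}\Big),\qquad \Phi=\frac1\pi\,\partial_{\bar z}b .$$
Both vanish for $|z|\le cR$. For every $n$,
$$|\Phi|+|\Phi_t|+R|\Phi_y|\lesssim_n|z|^{-2}(\delta R/|z|)^n. \tag{5.1}$$
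Let $d^2z$ be area measure. Stokes' theorem and the Cauchy–Pompeiu formula give
$$\int\Phi\,d^2z=\Theta(t),\qquad \int\frac{\Phi\,d^2z}{\xi^2-4z}=\frac1{\xi^2}\,\Theta\Big(t+\frac y{3\xi^2}\Big). \tag{5.2}$$

For $|z|\ge cR$, Lemma 3.1 gives $\|w\|_y\preceq1$ and $\int_R^{4R}\|w\|_y^2\,dy\preceq1$. Lemma 3.2 then gives
$$\int_R^{4R}|W-W_0|\,dy\preceq\kappa^{-1/2},\qquad \int_0^\tau\!\!\int_R^{4R}\big(|z||W-W_0|+|P|\big)\,dy\,dt\preceq\kappa^{3/2}. \tag{5.3}$$

Test (3.4) against $\chi\Phi$:
$$\int\chi\Phi W\,dy\,\Big|_0^\tau=\int_0^\tau\!\!\int\Big[\chi(\Phi_t-12z\Phi_y)W-3\chi\Phi_yQ-\chi'\Phi\,(3Q+12zW)-(\chi\Phi)_yP\Big]dy\,dt .$$
Integrate in $z$. All the integrals converge absolutely, by (5.1) and the bounds above.

The first term on the right contributes zero. To see this, note that $\pi(\Phi_t-12z\Phi_y)$ is the $\bar z$-derivative of
$$b_t-12zb_y=\Big(\frac1z-\frac1{\bar z}\Big)(\bar\partial\tilde\Theta)\Big(t+\frac y{12z}\Big).$$
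This function vanishes to infinite order on $\mathbb R$ and at infinity. Since $W$ is analytic and $|W|\preceq1$, Stokes' theorem applies in each half-plane.

The second term contributes zero because $\int\Phi\,d^2z$ does not depend on $y$.

By (5.1) and (5.3), dropping $P$ and replacing $W$ by $W_0$ in the remaining terms costs $O(R^{-1/4})$. Now (3.5) and (5.2) give the result. ∎

## 6. Existence for $T<T^*$

Fix $T<T_1<T_2<T^*(q_0)$.

The Galilean map $q\mapsto q(t,x+6ct)+c$ preserves solutions. Adding a constant to $q_0$ changes neither the hypotheses nor $T^*$. So in case (b) we may assume $L_{q_0}\ge2$. Put $c_*=0$ in case (a) and $c_*=2$ in case (b).

### 6.1 Approximation

Let $\theta_n=\theta(x/n)$, where $\theta\in C_c^\infty$, $0\le\theta\le1$, and $\theta=1$ on $[-1,1]$. Let $q_{0,n}-c_*$ be a mollification of $\theta_n^2(q_0-c_*)$, with a nonnegative kernel, within distance $1/n$ of it in $H^{-1}$. Then $q_{0,n}\to q_0$ in $H^{-1}_{\rm loc}$. The hypotheses hold uniformly for large $n$:

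- Multiplication by $\theta_n^2$ is uniformly bounded in $\|\cdot\|_{-1,\kappa}$ for $\kappa\ge1$. This controls $X_R^\pm$.
- The weight in $\mathcal N_{T_2}$ is $O((y+\xi^2)^{-1})$. On $\operatorname{supp}\varphi_y$, the function $\theta_n^2-\theta_n^2(y)$ is $O(1/n)$ in $C^1$, and it vanishes unless $|y|\sim n$. Together with tameness, this controls $\mathcal N_{T_2}$.
- In case (b), $\int\theta_n^2(q_0-2)|u|^2\ge-\int|(\theta_nu)'|^2\ge-\int|u'|^2-Cn^{-2}\int|u|^2$. Mollification preserves this bound, so $L_{q_{0,n}}\ge1$.

Classical inverse scattering gives global solutions $q_n$ of the form $c_*$ plus a Schwartz function. The spectrum of $L_{q_n(t)}$ is constant in time.

### 6.2 The a priori bound

In this subsection $q=q_n$. Let $Y_R=Y_R^++Y_R^-$ in case (a), and $Y_R=Y_R^+$ in case (b). The function $Y(\tau)=\sup_{R\ge R_0}Y_R(\tau)$ is finite and continuous, because $q\in C_tL^\infty$.

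Below, $C_0$ denotes constants independent of $n$, $K$ and $R_0$. In particular $Y(0)\le C_0$. We will prove that, for $R_0$ large in terms of $K$ and for $\tau\le T$,
$$Y(\tau)\le K\quad\Longrightarrow\quad Y(\tau)\le C_0\Big(1+\int_0^\tau Y\Big). \tag{6.1}$$
Taking $K=2C_0e^{C_0T}$, Gronwall's lemma and continuity then give $Y(T)\le K$.

So assume $Y(\tau)\le K$, and let $R\ge R_0$.

**The flux from the right.** Choose $0\le\Theta\le1$, equal to $1$ on $[0,T_1]$ and supported in $(-\infty,T_2)$. Let $\chi_1$ be a smooth nondecreasing step from $0$ to $1$, with $\operatorname{supp}\chi_1'\subset(1,7)$ and $\chi_1'>0$ on $[2,6]$.

Apply Proposition 5.1 to $\chi_1(y/R)-\chi_1(y/R')$, and let $R'\to\infty$. The flux at $R'$ tends to zero, since $q$ is bounded in $C^1$ and hence $j(t,y)\to0$ uniformly as $y\to\infty$. As $\rho\ge0$, we obtain
$$\frac1R\int_0^\tau\!\!\int_{2R}^{6R}j\lesssim\mathcal N_{T_2}(q(0))+C(K)R^{-1/4}\le C_0 .$$
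The cutoff in $j$ equals $1$ when $3(T_1-T)\xi^2\ge y$. So $Q\le j/3+C_0R\|\varphi_yq\|^2_{-1,\sqrt R}$ for $0<y\le6R$. Therefore
$$\frac1R\int_0^\tau\!\!\int_{2R}^{6R}Q\,dy\,dt\le C_0\Big(1+\int_0^\tau Y\Big). \tag{6.2}$$

**Case (a).** Take $z=R(-1+i)$. Then $\operatorname{Re}W_0$ and $|W_0|$ are both comparable to $\|\varphi_yq\|^2_{-1,\sqrt R}$. Choose $0\le\zeta\in C_c^\infty(-3,6)$, nondecreasing on $(-\infty,2]$, with $\zeta>0$ and $\zeta'>0$ on $[-2,2]$.

Test (3.4) against $\zeta(y/R)$. The bounds (5.3) now hold over $|y|\le6R$. So for $t\le\tau$,
$$\int\zeta(y/R)\operatorname{Re}W_0\,dy\,\Big|_0^t+\frac3R\int_0^t\!\!\int\zeta'(y/R)\,Q\le C_0\int_0^tY+C(K)R^{-1/4}.$$
The region where $\zeta'<0$ is controlled by (6.2). This proves (6.1).

**Case (b).** Here we have no information on the left. We obtain a flux of definite sign by pairing $q$ with its Darboux transform.

Let $\kappa=\sqrt R$ and $k=i\kappa$. Let $\psi_0$ and $\psi_\kappa$ be the positive Jost solutions at $+\infty$, at the energies $0$ and $-\kappa^2$. Both energies lie below the spectrum. Up to exponential factors in $t$, Jost solutions are Lax solutions. Put
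$$r=\psi_0'/\psi_0,\qquad w=\psi_\kappa'/\psi_\kappa+\kappa,\qquad d=r-\frac{\psi_\kappa'}{\psi_\kappa}=\frac{\kappa^2\int_x^\infty\psi_0\psi_\kappa}{\psi_0\psi_\kappa}>0 .$$

By (3.2) with $k=0$, the function $r$ solves $r_t+r'''=6r^2r'$, and hence so does $-r$. Moreover $r+\sqrt2$ is Schwartz. So $\tilde q=r^2-r'$ is another KdV solution of the form $2$ plus a Schwartz function. Its Jost solution at energy $-\kappa^2$ is a multiple of $d\psi_\kappa$. Let $\tilde w=w+d'/d$ be its Riccati variable.

By (3.2), both $v=w$ and $v=\tilde w$ satisfy
$$(v^2)_t+(v^2)'''=(3v'^2+3v^4-8\kappa v^3)'. \tag{6.3}$$
Write $d=\kappa e^\sigma$. The identity $d'=-\kappa^2-d(2r-d)$ gives
$$w+\tilde w=-2\kappa(\cosh\sigma-1)\le0,\qquad w^2-\tilde w^2=2\kappa(\sinh\sigma-\sigma)'.$$
The first relation implies $w^3+\tilde w^3\le0$. Since $|\sinh\sigma-\sigma|\le\cosh\sigma-1$, the second implies $\int\zeta\tilde w^2\le\int\zeta w^2+\int|\zeta'|(|w|+|\tilde w|)$ for weights $\zeta\ge0$. Hence
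$$\int\zeta\tilde w^2\le3\int\zeta w^2+2\int\zeta'^2/\zeta . \tag{6.4}$$

Let $\omega$ be a constant multiple of $\varphi^4$ with integral $1$. For $x_1\le R+2$ put
$$\omega_1=\omega(x-x_1),\qquad \omega_2=R^{-1}\omega(x/R-4),\qquad \zeta=\int_{-\infty}^x(\omega_1-\omega_2).$$
The integrals of $\omega_i''^2/\omega_i$, $\omega_i'^4/\omega_i^3$, $\zeta'^2/\zeta$ and $R\,\omega_2'^2/\omega_2$ are $O(1)$.

Test (6.3) against $\zeta$ and sum over $v=w,\tilde w$. At the left edge the cubic terms have the favorable sign. Using also $\int|\omega_i''|v^2\le\int\omega_iv^4+C$, we get
$$\sum_v\Big[\frac d{dt}\int\zeta v^2+2\int\omega_1(v'^2+v^4)\Big]\lesssim1+\sum_v\int\omega_2(v'^2+v^4+Rv^2). \tag{6.5}$$

For any real $v$, integrating the cross term by parts gives
$$\int\omega_2(v'^2+v^4)\le2\int\omega_2(v'+v^2)^2+C .$$
Apply this to $v=w,\tilde w,r$. For these, $v'+v^2$ equals $q+2\kappa w$, $\tilde q+2\kappa\tilde w$ and $q$ respectively. Since $\tilde q^2\le2(r'^2+r^4)$, and by (6.4) with the weight $\omega_2$, the right side of (6.5) is $\lesssim1+\int\omega_2(q^2+Rw^2)$. Thus
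$$\sup_{t\le\tau}\int\zeta w^2+\int_0^\tau\!\!\int\omega_1(w'^2+w^4)\lesssim1+\tau+\int\zeta w(0)^2+\int_0^\tau\!\!\int_{3R}^{5R}\Big(\frac{q^2}R+w^2\Big). \tag{6.6}$$

Lemma 3.1 also holds at the real point $z=-R$, without the factor $\delta^{-9}$. Indeed, $w$ is analytic in the disc $|z+R|\le R/2$, and we may apply the maximum principle there to $((z/R+1)^2-\frac14)^9\,w$.

Together with (6.2), this bounds the right side of (6.6) by
$$M=C_0\Big(1+\int_0^\tau Y\Big)\qquad\text{for all }x_1\in[-2,R+2].$$
Now use $q=w'-2\kappa w+w^2$. The choice $x_1=-2$ gives $X_R^+(q(t))\lesssim M+R^{-1/2}M^2$, and the last term is at most $1$ when $R_0$ is large. Averaging (6.6) over $x_1\in[-2,R+2]$ gives
$$\frac1R\int_0^\tau\!\!\int_0^Rq^2\lesssim(1+T)M .$$
This proves (6.1).

**Local bounds.** In both cases, $q_n$ is bounded in $L^\infty_tH^{-1}_{\rm loc}\cap L^2_tL^2_{\rm loc}$. In case (a) this is contained in $Y(T)\le K$. In case (b), use (6.6) with arbitrary $x_1$, taking $R$ so large that Lemma 3.1 applies at time $0$ on $\operatorname{supp}\zeta$.

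### 6.3 Passage to the limit

Pass to a subsequence with $q_n\rightharpoonup q$ in $L^2_tL^2_{\rm loc}$. Fix a bounded interval $J$, and take $z=i\kappa^2$ with $\kappa$ large.

**Convergence of the Riccati variables.** By Lemma 3.1, (3.6) and (3.1), the functions $w_n$ are bounded in $L^\infty_tL^2(J)\cap L^2_tH^1(J)$. Hence they are bounded in $L^6_{t,x}$. By (3.2) they solve
$$w_t+w'''=\Gamma',\qquad \Gamma=6ikw^2+2w^3\in L^2_{t,x}. \tag{6.7}$$
By the Aubin–Lions lemma, a subsequence converges in $L^2_{t,x}\cap C_tH^{-1}$. The limit $w$ satisfies (6.7) and (3.1).

**Continuity in time.** Let $v=w_\epsilon-w_{\epsilon'}$ be the difference of two spatial mollifications of $w$. For a test function $\phi\ge0$ in $J$,
$$\frac d{dt}\int\phi|v|^2=\int\phi'''|v|^2-3\int\phi'|v'|^2-2\operatorname{Re}\int(\phi\bar v)'(\Gamma_\epsilon-\Gamma_{\epsilon'}).$$
The right side tends to zero in $L^1(0,T)$. So $w\in C_tL^2_{\rm loc}(J)$, and hence $q\in C_tH^{-1}_{\rm loc}(J)$.

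**The equation.** The same mollification justifies
$$(w^2)_t+(w^2)'''=(3w'^2+8ikw^3+3w^4)'.$$
Add to this $(\partial+2ik)$ applied to (6.7). By (3.1), the result is exactly $q_t+q'''=3(q^2)'$.

**The initial value.** By (3.1), the sequence $w_n(0)'$ is precompact in $H^{-1}_{\rm loc}(J)$. So $w_n(0)\to w(0)$ in $L^2_{\rm loc}(J)$, and $q(0)=q_0$.

**The Lax pair.** Fix any $z$, and take Lax solutions $\psi_n$ with the same initial coordinates $\gamma$. By (2.2) and (1.1), they are locally bounded in $L^\infty_tH^1\cap L^2_tH^2$, and $\partial_t\psi_n$ is locally bounded in $L^2_tH^{-1}$. A subsequence therefore converges locally uniformly and in $L^2_tH^1_{\rm loc}$. This suffices to pass to the limit in (1.1). The coordinates of the limit are continuous in $t$, so the limit lies in $C_tH^1_{\rm loc}$.

Thus $q$ is a solution, and it is unique by Theorem 1. By lower semicontinuity,
$$\sup_{R\ge1}Y_R^+(T)<\infty. \tag{6.8}$$
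This bound persists when the Galilean map is undone.

## 7. Non-existence for $T>T^*$

The difficulty is that a hypothetical solution obeys no bounds at infinity. The next argument needs bounds only on the initial datum and on the solution near $x=0$.

**Proposition 7.1.** *If $q$ is a solution on $[0,T]$ and $q_0$ is tame at $+\infty$, then $\mathcal N_{T/40}(q_0)<\infty$.*

*Proof.* After decreasing $T$ by less than a tenth, we may assume $q(T)\in L^2_{\rm loc}$. It then suffices to prove $\mathcal N_{T/36}(q_0)<\infty$.

**A Lax solution without zeros.** Let $p=1_{(-30,30)}\,q(T)$. Let $f$ solve $L_pf=k^2f$, with $f=e^{ikx+4ik^3T}$ for $x\ge30$. Let $\psi$ be the Lax solution for $q$ that equals $f$ on $(-30,30)$ at time $T$. It is entire in $k$.

For large $R$ consider
$$\Omega=\{z:\ R<E<4R,\ 0<\eta<R/2\}.$$
If $z\in\Omega$ and $|z'-z|<|z|/2$, then $6\operatorname{Re}z'-2\ge2R$. For $z'$ in the upper half-plane, $I(T,30)>0$. So for all such $z'$, (2.3) gives
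$$I(t,x)>0\qquad\text{for }x\le26+2R(T-t). \tag{7.1}$$
For real $k>0$, Lemma 2.2 gives $\operatorname{Im}(\bar\psi\psi')=k$ everywhere.

So $\psi$ has no zeros in the region (7.1), up to and including the real segment of $\partial\Omega$. Choose the branch of $\log\psi$ that continues the branch of $\log f$ equal to $ikx+4ik^3T$ for $x\ge30$.

Put $\mathcal H(z)=H(t=0,\,y=RT;\,z)$. It is analytic in $\Omega$ and continuous up to the real segment. There $\operatorname{Im}w=k(|\psi|^{-2}-1)$, and therefore
$$\operatorname{Im}\mathcal H=-k\,\big\langle\log|\psi|^2+|\psi|^{-2}-1\big\rangle\le0. \tag{7.2}$$

**Computing $\mathcal H$.** We integrate (3.3) along three segments. Lemma 3.1 applies on the first because $f$ is a right Weyl solution for $p$. It applies on the other two by (7.1).

1. At $t=T$, go from $y=31$, where $H=0$, to $y=0$, using $f$ and $p$. Since $p\in L^2$, we have $|W|\preceq\kappa^{-2}$.
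2. At $y=0$, go from $t=T$ to $t=0$. Here $\|w\|_0\preceq\min\{1,\kappa^{-1}(1+\|q(t)\|_{L^2(-21,21)})\}$. By Lemma 3.2, $\int_0^T(|z||W-W_0|+|P|)\,dt\preceq\kappa^{-1/2}$.
3. At $t=0$, go from $y=0$ to $y=RT$. Tameness gives $\int_0^{RT}\|w\|_y^2\,dy\preceq1$. By Lemma 3.2, $\int_0^{RT}|W-W_0|\,dy\preceq\kappa^{-1/2}$.

Using (3.5), we obtain
$$\mathcal H(z)=c_R+\int\frac{\nu(\xi)\,d\xi}{\xi^2-4z}+D(z),\qquad |D|\preceq R^{-1/4}\ \text{ in }\Omega .$$
Here $c_R$ is a real constant, $D$ is analytic, and
$$\nu(\xi)=\int_0^{RT}S_{q_0}(y,\xi)\,dy-3\xi^2\int_0^TS_{q(t)}(0,\xi)\,dt .$$

**Boundary values.** Take $0\le h\in C_c^\infty(1,4)$ with $h=1$ on $[3/2,3]$. Uniformly for small $\eta$,
$$\Big|\int h(E/R)\,D(E+i\eta)\,dE\Big|\lesssim R^{3/4}.$$
Indeed, in the variable $z/R$, a fixed number of antiderivatives of $D$ yields a function that is $O(R^{-1/4})$ up to the real axis. Integration by parts moves the derivatives onto $h$.

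Take imaginary parts, let $\eta\downarrow0$, and use (7.2). This gives $\int h(\xi^2/4R)\,\nu\,d\xi\le CR^{3/4}$. Dividing by $R$,
$$\int_0^{RT}\!\!\int_{6R\le\xi^2\le12R}\frac{S_{q_0}}{\xi^2}\,d\xi\,dy\lesssim\int_0^T\!\!\int_{4R\le\xi^2\le16R}S_{q(t)}(0,\xi)\,d\xi\,dt+R^{-1/4}.$$

Sum over large dyadic $R$. The right sides are summable, because $\int_0^T\!\int\varphi^2q^2<\infty$. The regions on the left cover $\{1<y<T\xi^2/12\}$, apart from a bounded set. ∎

**End of the proof of Theorem 2.** Suppose that a solution exists on $[0,T]$ with $T>T^*=T^*(q_0)$. By Proposition 7.1, $T^*>0$. Put $s=(T-T^*)/40$, and choose $\tau\in(0,T^*)$ with $\tau+s/2>T^*$.

By Theorem 1, the solution agrees on $[0,\tau]$ with the one constructed in Section 6. So (6.8) holds on $[0,\tau]$, and in particular $q(\tau)$ is tame at $+\infty$. Proposition 7.1, applied on $[\tau,T]$, gives $\mathcal N_s(q(\tau))<\infty$.

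Choose $0\le\Theta\le1$, equal to $1$ on $[0,\tau+s/2]$ and supported in $(-\infty,\tau+s)$. Apply Proposition 5.1 to $\chi=\chi_1(y/R)-\chi_1(y/R')$, with $R$ fixed and large. Since $j\le3Q$, the flux terms are bounded uniformly in $R'$ by (6.8). Hence
$$\int\chi\rho(0)\,dy\le\mathcal N_s(q(\tau))+C .$$
Letting $R'\to\infty$ gives $\mathcal N_{\tau+s/2}(q_0)<\infty$. This contradicts the definition of $T^*$. ∎

## 8. Proof of Corollary 3

**Part 1.** The square roots of $X_R^+$ and $\mathcal N_T$ are seminorms, so we treat each $f_i$ separately. Each is clearly tame at $+\infty$. Also $\mathcal N_T(f_1)\lesssim_T\|f_1\|_{H^{-1}}^2$. For $s\ge0$,
$$\int_{3T\xi^2>y}\xi^{-2}S_f\,d\xi\le(3T/y)^{1+s}\,\|\varphi_yf\|_{H^s}^2 .$$
This is integrable in $y$ for $f_2$, and for $f_3$ with $s=0$.

**Part 2.** By Birkhoff's ergodic theorem, $q_0$ is almost surely tame at both ends. The function $\mathbb E\,S_{q_0}(y,\xi)$ does not depend on $y$, and its integral in $\xi$ is $\mathbb E\,q_0(0)^2$. Hence
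$$\mathbb E\,\mathcal N_T(q_0)\le3T\,\mathbb E\,q_0(0)^2<\infty .$$
Negative times follow from the symmetry $q(t,x)\mapsto q(-t,-x)$.

**Part 3.** For large $x$ write $q_0=g\cos\vartheta$, with the stated amplitude $g$ and phase $\vartheta$. All derivatives of $\vartheta$ of order at least two are bounded, and $g^{(n)}=O(g)$. So on $\operatorname{supp}\varphi_y$, the datum is the real part of $g(y)e^{i\vartheta'(y)x}$ times a uniformly smooth function.

It follows that $\int S_{q_0}\,d\xi$ is comparable to $g(y)^2$. For each $\epsilon>0$, all but $O(y^{-10})$ of this mass lies where $\big||\xi|/\vartheta'(y)-1\big|\le\epsilon$.

In both examples $\int^\infty g^2/\vartheta'^2\,dy=\infty$. In the first, $3T\vartheta'(y)^2/y=27T/4$, so $T^*=4/27$. In the second, this ratio tends to infinity for every $T>0$, so $T^*=0$. ∎
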